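\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sine}{\mathrm{Sine}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title{Monotonicity in the temperature of circular beta-ensembles\\ and of the Sine-beta process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the circular $\beta$-ensemble with any number of particles, and its limit $\Sine_\beta$, become more rigid as $\beta$ increases. The comparison holds between any two values of $\beta$, and for every submodular, translation invariant function of the counting function or of the labelled positions. In particular, the number of points in an interval and the spacings of every order decrease in the convex order, their variances are strictly decreasing, and the hole probabilities and the moments of the discrepancy are non-increasing.
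\end{abstract}

\section{Introduction}

Let $n\geq2$ and $\beta\geq0$, and let $(\theta_1,\dots,\theta_n)\in[0,2\pi)^n$ have a density proportional to
\begin{equation}\label{cbe}
e^{-\beta W(\theta)},\qquad W(\theta)=-\sum_{j<k}\log|e^{i\theta_j}-e^{i\theta_k}|.
\end{equation}
This is the \emph{circular $\beta$-ensemble} of Dyson \cite{Dyson}. We represent it by the set
\[\Xi_{n,\beta}=\{\theta_1,\dots,\theta_n\}+2\pi\Z,\]
a stationary point process on $\R$ with intensity $n/(2\pi)$. For $\beta>0$, the dilated process $n\,\Xi_{n,\beta}$ converges to $\Sine_\beta$, which is also the bulk limit of the Gaussian $\beta$-ensembles (see Theorem \ref{limit}).

Consider a stationary simple point process with intensity $\rho$, and label its points so that $\dots<X_0\leq0<X_1<\dots$. We write $N(I)$ for the number of points in $I$. The \emph{counting function} is given by $H(t)=j$ for $t\in[X_j,X_{j+1})$, so that $N((s,t])=H(t)-H(s)$. The positions $Y=(Y_l)_{l\in\Z}$ seen from a typical point, with $Y_0=0$, are defined in law by Campbell's formula
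\begin{equation}\label{campbell}
\E\sum_{j\in\Z}g\big(X_j,(X_{j+l}-X_j)_{l\in\Z}\big)=\rho\int_\R\E[g(x,Y)]\,dx\qquad\text{for measurable }g\geq0.
\end{equation}
Thus $Y_k$ is the spacing of order $k$. For $\Xi_{n,\beta}$, the typical point is one of the $n$ particles chosen uniformly.

\paragraph{}
At $\beta=0$ the particles are independent, and as $\beta\to\infty$ they freeze on a regular polygon. The problem addressed here is whether this transition is monotone. For instance, when $n$ and the interval $I$ are fixed, do the number variance $\Var N(I)$, the hole probability $\Prob(N(I)=0)$ and the variance of the spacing $Y_1$ decrease with $\beta$? Does the same hold for $\Sine_\beta$? The usual description of $\beta$ as the strength of the repulsion suggests so, but we know of no earlier proof, for general $n$ or for $\Sine_\beta$, for any of these quantities.

\paragraph{}
For a bounded statistic $f$ and $\beta>0$,
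\begin{equation}\label{derivative}
\frac{d}{d\beta}\E[f]=-\Cov(W,f),
\end{equation}
so a correlation inequality is needed. The FKG inequality does not provide it, because neither $W$ nor the above statistics are monotone in the ordered positions. Some restriction on $f$ is also necessary. Take $n=2$ and $A=(0,\frac\pi2)\cup(\pi,\frac{3\pi}2)$. The two particles become antipodal as $\beta\to\infty$, hence
\begin{equation}\label{twoarcs}
\Prob(N(A)=0)=\tfrac14\ \text{ for }\beta=0,\qquad \Prob(N(A)=0)\to\tfrac12\ \text{ as }\beta\to\infty.
\end{equation}

We work with functions which are submodular and translation invariant. The ensemble can be built by composing random increasing maps whose law is rotation invariant. Increasing maps preserve submodularity, and the average over rotations preserves translation invariance. Together, the two properties force convexity at each stage of the construction, and Jensen's inequality then compares two temperatures one stage at a time.

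\paragraph{}
This gives Proposition \ref{cmv}, a comparison between random CMV matrices with rotation invariant coefficients. From it we deduce Theorem \ref{main}, the main result, which orders the processes $\Xi_{n,\beta}$ and $\Sine_\beta$ over the whole range of $\beta$. Proposition \ref{counts} answers the three questions above, and Proposition \ref{global} treats statistics which involve the whole configuration.

\paragraph{}
Earlier work is discussed in the remainder of this section, and the statements are collected in Section 2. Section 3 studies the maps from which the ensemble is built. Proposition \ref{cmv} and Theorem \ref{main} are established in Section 4, and their consequences in Section 5. The known theorems on which we rely are stated in the Appendix.

\paragraph{Link with asymptotic results.}
Killip and Nenciu \cite{KN} realized \eqref{cbe} as the spectrum of a CMV matrix with independent coefficients. Killip and Stoiciu \cite{KS} studied the Pr\"ufer phase of such matrices and found a transition from Poisson to clock statistics through the circular $\beta$-ensembles. Our proof uses their representation. The Poisson limit of $\Sine_\beta$ as $\beta\to0$ is due to Allez and Dumaz \cite{AD}. The dependence on $\beta$ is also explicit in the asymptotics of large gaps \cite{VV09} and of overcrowding \cite{HV}, and Najnudel and Vir\'ag \cite{NV} proved logarithmic variance bounds with constants depending on $\beta$. These results do not order two given temperatures on an interval of given length.

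\paragraph{Link with comparisons at the edge.}
Pedreira \cite{Pedreira} proved a stochastic ordering in $\beta$ of suitably rescaled Tracy--Widom laws. Baslingker \cite{Baslingker} obtained versions for the largest eigenvalues of the Hermite and Laguerre ensembles. In our setting the means of $N(I)$ and $Y_k$ do not depend on $\beta$, so the relevant comparison is one of variability.

\paragraph{Link with stochastic orders.}
Comparing one-dimensional diffusions through convex functions and the size of their noise is a classical idea, see Hajek \cite{Hajek} and El Karoui, Jeanblanc-Picqu\'e and Shreve \cite{EJS}. For a single interval, our argument is of this kind. In several dimensions, diffusion semigroups rarely preserve convexity \cite{JT}, which is why we propagate a smaller class. That class consists of the L-convex functions of discrete convex analysis \cite{Murota}. Their convexity in finite dimension is known \cite{MS}; Lemma \ref{convex} gives a direct proof in the setting that we need. The resulting comparison is a form of the supermodular order \cite{MullerStoyan}, whose Gaussian prototypes are the Slepian and Sudakov--Fernique inequalities. The directionally convex order of point processes compares the hole probabilities of all bounded Borel sets \cite{BY}, so \eqref{twoarcs} shows that it cannot be used here.

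\paragraph{Link with other works.}
The closest results that we know in the bulk lead to comparisons with the endpoint $\beta=0$. The spacings are log-concave, by Baslingker, Krishnapur and Madiman \cite{BKM} and Johnston \cite{Johnston}, and the latter deduces that a spacing is dominated in the convex order by an exponential variable. Nikeghbali \cite{Nik} proves that the number of points of $\Sine_\beta$ in an interval is a sum of independent Bernoulli variables, and such a sum is dominated in the convex order by a Poisson variable. We compare two arbitrary values of $\beta$, and we also treat joint laws.

\section{Main results}

We write $\vee$ and $\wedge$ for the coordinatewise, or pointwise, maximum and minimum.

\begin{definition}
Let $\mathbb{A}$ be $\Z$ or $\R$. A continuous function $F:\mathbb{A}^m\to\R$ is \textbf{L-convex} if, for all $x,y\in\mathbb{A}^m$ and $c\in\mathbb{A}$,
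\[F(x\vee y)+F(x\wedge y)\leq F(x)+F(y),\qquad F(x_1+c,\dots,x_m+c)=F(x).\]
For two stationary point processes with the same intensity, we say that $\Xi$ is \textbf{more rigid} than $\Xi'$, and write $\Xi\preceq\Xi'$, if
\begin{align}
\E\,F(H(t_1),\dots,H(t_m))&\leq\E\,F(H'(t_1),\dots,H'(t_m)),\label{heights}\\
\E\,G(Y_0,\dots,Y_{m-1})&\leq\E\,G(Y'_0,\dots,Y'_{m-1})\label{positions}
\end{align}
for all $m\geq1$, all $t_1,\dots,t_m\in\R$, and all L-convex $F:\Z^m\to\R$ and $G:\R^m\to\R$ with at most polynomial growth.
\end{definition}

This relation is unchanged when both processes are dilated by the same factor.

\paragraph{}
For $\alpha$ in the open unit disc, set
\[h_\alpha(x)=x-2\operatorname{Im}\log(1-\alpha e^{ix}),\qquad x\in\R,\]
with the principal logarithm. The \emph{Pr\"ufer phases} associated with $\alpha_0,\dots,\alpha_{n-2}$ are
\begin{equation}\label{prufer}
\psi_0(t)=t,\qquad\psi_{k+1}(t)=t+h_{\alpha_k}(\psi_k(t)).
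\end{equation}
For $\eta\in\R$, the set
\begin{equation}\label{points}
\Xi=\{t\in\R:\psi_{n-1}(t)+\eta\in2\pi\Z\}
\end{equation}
consists of the eigenangles of the CMV matrix with coefficients $\alpha_0,\dots,\alpha_{n-2},e^{i\eta}$, see \cite[Section 2]{KS}. Given $r\in[0,1)^{n-1}$, we denote by $\Xi^r$ the process \eqref{points} obtained when $\alpha_k=r_ke^{i\omega_k}$ and $\omega_0,\dots,\omega_{n-2},\eta$ are independent and uniform on $[0,2\pi)$.

\begin{proposition}[Monotonicity in each coefficient]\label{cmv}
The process $\Xi^r$ is stationary with intensity $n/(2\pi)$. If $r_k\leq r'_k$ for all $k$, then $\Xi^r\preceq\Xi^{r'}$.
\end{proposition}

The circular ensemble is a mixture of the processes $\Xi^r$, in which the moduli $r_k$ decrease with $\beta$. This leads to our main result.

\begin{theorem}\label{main}
(i) For all $n\geq2$ and $0\leq\beta<\beta'$, we have $\Xi_{n,\beta'}\preceq\Xi_{n,\beta}$.

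(ii) For all $0<\beta<\beta'$, we have $\Sine_{\beta'}\preceq\Sine_\beta$.
\end{theorem}

\begin{remark}
By \eqref{derivative}, assertion (i) is a correlation inequality. The logarithmic energy $W$ has a non-negative covariance with every L-convex function of the counting function or of the labelled positions.
\end{remark}

In the next two propositions, the process is either $\Xi_{n,\beta}$, with $n$ fixed and $\beta\geq0$, or $\Sine_\beta$, with $\beta>0$. Its intensity is $\rho$, and expectations may be equal to $+\infty$.

\begin{proposition}[Counts and spacings]\label{counts}
Let $I$ be a bounded interval of positive length and let $k\geq1$.

(i) For every convex lower semicontinuous $\varphi:\R\to(-\infty,+\infty]$, the quantities $\E\,\varphi(N(I))$ and $\E\,\varphi(Y_k)$ are non-increasing in $\beta$. So is $\Prob(N(I)=0)$.

(ii) For $\Xi_{n,\beta}$, if $|I|<2\pi$ and $k\leq n-1$, then $\Var N(I)$, $\Var Y_k$ and $\Prob(N(I)=0)$ are strictly decreasing in $\beta$.

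(iii) For $\Sine_\beta$, the variances $\Var N(I)$ and $\Var Y_k$ are strictly decreasing in $\beta$.
\end{proposition}

\begin{remark}
For $s>0$, the function $V(y)=|1-e^{iy}|^{-s}$ is convex on $(0,2\pi)$, and
\[\E\sum_{j\neq k}|e^{i\theta_j}-e^{i\theta_k}|^{-s}=n\sum_{k=1}^{n-1}\E\,V(Y_k).\]
Hence all the mean Riesz energies of the circular ensemble are non-increasing in $\beta$.
\end{remark}

For $L>0$, $m\geq2$ and $p\geq1$, the discrepancy and the distance to a lattice are defined by
\[D_L=\sup_{0\leq s<t\leq L}\big|N((s,t])-\rho(t-s)\big|,\qquad\Delta_{m,p}=\min_{c\in\R}\sum_{j=0}^{m-1}\Big|Y_j-\frac j\rho-c\Big|^p.\]

\begin{proposition}[Global statistics]\label{global}
For every convex non-decreasing $\varphi:\R\to\R$, the quantity $\E\,\varphi(D_L)$ is non-increasing in $\beta$. So is $\E\,\Delta_{m,p}$.
\end{proposition}

\begin{remark}
Not every convex function of the spacings is L-convex. In particular, we make no claim about the largest spacing. For the hole probability of $\Sine_\beta$, we prove monotonicity but not strict monotonicity.
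\end{remark}

These conclusions are summarized in Table \ref{summary}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Statistic & $\Xi_{n,\beta}$ ($|I|<2\pi$, $k<n$) & $\Sine_\beta$\\\hline
$\Var N(I)$, $\Var Y_k$ & strictly decreasing & strictly decreasing\\\hline
$\Prob(N(I)=0)$ & strictly decreasing & non-increasing\\\hline
$\E\,\varphi(N(I))$, $\E\,\varphi(Y_k)$ for convex $\varphi$ & non-increasing & non-increasing\\\hline
$\E\,D_L^p$, $\E\,\Delta_{m,p}$ for $p\geq1$ & non-increasing & non-increasing\\\hline
\end{tabular}
\caption{Behaviour of the statistics as $\beta$ increases.}\label{summary}
\end{table}

\section{Properties of the phase}

For an integer $d\geq1$, let $\cH_d$ be the set of continuous, strictly increasing functions $\psi:\R\to\R$ such that $\psi(t+2\pi)=\psi(t)+2\pi d$. We equip it with the uniform distance. It is convex, and it is stable under $\vee$, $\wedge$ and the addition of constants. Let $\cL_d$ be the set of continuous functionals $\Phi:\cH_d\to\R$ such that
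\begin{equation}\label{class}
\Phi(\psi\vee\chi)+\Phi(\psi\wedge\chi)\leq\Phi(\psi)+\Phi(\chi),\qquad\Phi(\psi+c)=\Phi(\psi)
\end{equation}
for all $\psi,\chi\in\cH_d$ and $c\in\R$. One step of \eqref{prufer} is the map
\[(T_\alpha\psi)(t)=t+h_\alpha(\psi(t)).\]

\begin{lemma}\label{step}
The map $(\alpha,\psi)\mapsto T_\alpha\psi$ is continuous from $\{|\alpha|<1\}\times\cH_d$ to $\cH_{d+1}$, and
\begin{gather}
T_\alpha(\psi\vee\chi)=T_\alpha\psi\vee T_\alpha\chi,\qquad T_\alpha(\psi\wedge\chi)=T_\alpha\psi\wedge T_\alpha\chi,\label{lattice}\\
T_\alpha(\psi+c)=T_{\alpha e^{ic}}\psi+c.\label{rotation}
\end{gather}
Moreover, if $0\leq r<r'<1$ and $P_q(\omega)=(1-q^2)/|1-qe^{i\omega}|^2$, then
\begin{equation}\label{poisson}
T_{re^{i\omega}}\psi=\int_0^{2\pi}P_{r/r'}(\omega-\omega')\,T_{r'e^{i\omega'}}\psi\,\frac{d\omega'}{2\pi}.
\end{equation}
\end{lemma}

\begin{proof}
The function $h_\alpha(x)-x$ is $2\pi$-periodic in $x$, and uniformly continuous on $\{|\alpha|\leq r\}\times\R$ for each $r<1$. Also,
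\[h_\alpha'(x)=1+2\operatorname{Re}\frac{\alpha e^{ix}}{1-\alpha e^{ix}}=\frac{1-|\alpha|^2}{|1-\alpha e^{ix}|^2}>0.\]
This gives the first assertion and \eqref{lattice}. Identity \eqref{rotation} follows from $h_\alpha(x+c)=h_{\alpha e^{ic}}(x)+c$. Finally, $\alpha\mapsto h_\alpha(x)$ is harmonic in the unit disc, and \eqref{poisson} is Poisson's formula on the circle of radius $r'$, applied at each $t$.
\end{proof}

\begin{lemma}\label{convex}
Every $\Phi\in\cL_d$ is convex.
\end{lemma}

\begin{proof}
Fix $\psi\in\cH_d$. Call a continuous $2\pi$-periodic function $u$ admissible if $\psi+u$ and $\psi-u$ belong to $\cH_d$, and then set
\[J(u)=\Phi(\psi+u)+\Phi(\psi-u).\]
Let $u$ be admissible and $c\in\R$. The functions $\psi+(u-c)$ and $\psi-(u-c)$ belong to $\cH_d$. Their maximum is $\psi+|u-c|$ and their minimum is $\psi-|u-c|$. Hence $|u-c|$ is admissible, and the two properties in \eqref{class} give
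\[J(u)=J(u-c)\geq J(|u-c|).\]
Write $\osc u=\max u-\min u$. For $c=\frac12(\max u+\min u)$, we have $0\leq|u-c|\leq\frac12\osc u$. By iteration we obtain admissible functions $u_l$, $l\geq1$, such that
\[0\leq u_l\leq2^{-l}\osc u,\qquad J(u)\geq J(u_l).\]
Since $\Phi$ is continuous, $J(u)\geq J(0)=2\Phi(\psi)$. Any two elements of $\cH_d$ can be written as $\psi\pm u$, so $\Phi$ is midpoint convex. Being continuous, it is convex.
\end{proof}

For $r\in[0,1)$ and a continuous functional $\Phi$ on $\cH_{d+1}$, define
\[(Q_r\Phi)(\psi)=\int_0^{2\pi}\Phi(T_{re^{i\omega}}\psi)\,\frac{d\omega}{2\pi},\qquad\psi\in\cH_d.\]

\begin{lemma}\label{operator}
Let $\Phi\in\cL_{d+1}$. Then $Q_r\Phi\in\cL_d$, and $Q_r\Phi\leq Q_{r'}\Phi$ whenever $0\leq r<r'<1$.
\end{lemma}

\begin{proof}
The functional $Q_r\Phi$ is continuous because the integrand is jointly continuous and $\omega$ ranges over a compact set. By \eqref{lattice}, each functional $\psi\mapsto\Phi(T_\alpha\psi)$ satisfies the inequality in \eqref{class}, and so does their average. By \eqref{rotation},
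\[(Q_r\Phi)(\psi+c)=\int_0^{2\pi}\Phi(T_{re^{i(\omega+c)}}\psi+c)\,\frac{d\omega}{2\pi}=(Q_r\Phi)(\psi).\]
Thus $Q_r\Phi\in\cL_d$.

By \eqref{poisson}, Lemma \ref{convex} and Jensen's inequality,
\begin{equation}\label{jensen}
\Phi(T_{re^{i\omega}}\psi)\leq\int_0^{2\pi}P_{r/r'}(\omega-\omega')\,\Phi(T_{r'e^{i\omega'}}\psi)\,\frac{d\omega'}{2\pi}.
\end{equation}
To justify Jensen's inequality here, split the circle into small arcs and move the mass that the Poisson kernel gives to each arc to one point of that arc. Convexity applies to the resulting finite convex combinations. These converge uniformly to $T_{re^{i\omega}}\psi\in\cH_{d+1}$ as the mesh goes to zero, and \eqref{jensen} follows from the continuity of $\Phi$.

Integrating \eqref{jensen} with respect to $d\omega/(2\pi)$ gives $Q_r\Phi\leq Q_{r'}\Phi$.
\end{proof}

It remains to express the statistics in \eqref{heights} and \eqref{positions} through functionals of this class.

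\begin{lemma}\label{functionals}
Let $F:\Z^m\to\R$ and $G:\R^m\to\R$ be L-convex, and let $t_1,\dots,t_m\in\R$. The functionals
\begin{align*}
\Phi_F(\psi)&=\int_0^{2\pi}F\left(\Big\lfloor\frac{\psi(t_1)+\eta}{2\pi}\Big\rfloor,\dots,\Big\lfloor\frac{\psi(t_m)+\eta}{2\pi}\Big\rfloor\right)\frac{d\eta}{2\pi},\\
\Psi_G(\psi)&=\int_0^{2\pi n}G\big(\psi^{-1}(s),\psi^{-1}(s+2\pi),\dots,\psi^{-1}(s+2\pi(m-1))\big)\frac{ds}{2\pi n}
\end{align*}
are bounded and belong to $\cL_n$. If the process \eqref{points} is stationary, with $\eta$ uniform on $[0,2\pi)$ and independent of $\psi_{n-1}$, then
\begin{equation}\label{representation}
\E\,F(H(t_1),\dots,H(t_m))=\E\,\Phi_F(\psi_{n-1}),\qquad\E\,G(Y_0,\dots,Y_{m-1})=\E\,\Psi_G(\psi_{n-1}).
\end{equation}
\end{lemma}

\begin{proof}
The functions $F$ and $G$ depend only on the differences between their arguments. In both integrands these differences are bounded uniformly over $\psi\in\cH_n$, so the integrands are bounded.

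The first integrand is $2\pi$-periodic in $\eta$. The second is $2\pi n$-periodic in $s$, because $\psi^{-1}(s+2\pi n)=\psi^{-1}(s)+2\pi$. Adding a constant to $\psi$ only shifts the variable of integration, so it changes neither functional.

Since the floor function is non-decreasing, it commutes with $\vee$ and $\wedge$. Moreover,
\[(\psi\vee\chi)^{-1}=\psi^{-1}\wedge\chi^{-1},\qquad(\psi\wedge\chi)^{-1}=\psi^{-1}\vee\chi^{-1}.\]
Both integrands therefore satisfy the inequality in \eqref{class}.

For a given $\psi$ and all but finitely many $\eta\in[0,2\pi)$, the first integrand is constant in a neighbourhood of $\psi$. If $\|\chi-\psi\|_\infty\leq\delta$, then $\psi^{-1}(s-\delta)\leq\chi^{-1}(s)\leq\psi^{-1}(s+\delta)$, so the second integrand is continuous in $\psi$. Dominated convergence shows that both functionals are continuous. Hence they belong to $\cL_n$.

Finally, write $\psi=\psi_{n-1}$. The first identity in \eqref{representation} follows from
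\[H(t)=\Big\lfloor\frac{\psi(t)+\eta}{2\pi}\Big\rfloor-\Big\lfloor\frac{\psi(0)+\eta}{2\pi}\Big\rfloor.\]
For the second, formula \eqref{campbell} applied over one period gives
\[\E\,G(Y_0,\dots,Y_{m-1})=\frac1n\,\E\sum_{j=1}^nG(X_j,\dots,X_{j+m-1}).\]
The summand is $n$-periodic in $j$, so we may let $X_j$ run over the $n$ consecutive points $\psi^{-1}(2\pi l-\eta)$, $1\leq l\leq n$. Averaging over $\eta$ with $s=2\pi l-\eta$ gives $\Psi_G(\psi)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The theorem rests on the comparison for deterministic moduli, which we treat first.

\begin{proof}[Proof of Proposition \ref{cmv}]
By Lemma \ref{step}, $\psi_k\in\cH_{k+1}$. Hence $\Xi^r$ is $2\pi$-periodic with $n$ points per period. For $c\in\R$, identity \eqref{rotation} shows that the functions $t\mapsto\psi_k(t+c)-(k+1)c$ satisfy \eqref{prufer} with coefficients $\alpha_ke^{i(k+1)c}$. These have the same joint law as the $\alpha_k$, and $\eta+nc$ is uniform modulo $2\pi$. Thus $\Xi^r$ is stationary, with intensity $n/(2\pi)$.

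Let $\Phi\in\cL_n$. By the independence of the $\omega_k$,
\begin{equation}\label{product}
\E\,\Phi(\psi_{n-1})=(Q_{r_0}Q_{r_1}\cdots Q_{r_{n-2}}\Phi)(\psi_0).
\end{equation}
Fix $k\in\{0,\dots,n-2\}$. By the first part of Lemma \ref{operator} and backward induction, the functional
\[\Phi^{(k)}=Q_{r_{k+1}}\cdots Q_{r_{n-2}}\Phi\]
belongs to $\cL_{k+2}$, where $\Phi^{(n-2)}=\Phi$. By the second part, $Q_{r_k}\Phi^{(k)}$ is pointwise non-decreasing in $r_k$. The operators $Q_{r_0},\dots,Q_{r_{k-1}}$ preserve pointwise inequalities. Therefore \eqref{product} is non-decreasing in each $r_k$.

Taking $\Phi=\Phi_F$ and $\Phi=\Psi_G$ and using \eqref{representation}, we obtain \eqref{heights} and \eqref{positions}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{(i)} Let $U_0,\dots,U_{n-2}$ be independent, uniform on $(0,1)$ and independent of $(\omega_0,\dots,\omega_{n-2},\eta)$. For $\beta>0$, set
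\begin{equation}\label{radii}
r_k(\beta)=\Big(1-U_k^{2/(\beta(k+1))}\Big)^{1/2}.
\end{equation}
Then $\Prob(r_k(\beta)>r)=(1-r^2)^{\beta(k+1)/2}$. By Theorem \ref{KN}, the process \eqref{points} with $\alpha_k=r_k(\beta)e^{i\omega_k}$ has the law of $\Xi_{n,\beta}$.

If $0<\beta<\beta'$, then $r_k(\beta')\leq r_k(\beta)$ for all $k$. We apply Proposition \ref{cmv} conditionally on the $U_k$ and take expectations in \eqref{representation}. This gives $\Xi_{n,\beta'}\preceq\Xi_{n,\beta}$.

The case $\beta=0$ follows by letting $\beta\downarrow0$, since the statistics are bounded and the density \eqref{cbe} converges in $L^1$ to the uniform one. No growth condition on $F$ or $G$ has been used so far.

\medskip
\textbf{(ii)} By (i) and dilation, it suffices to show that, for fixed $\beta>0$, the expectations in \eqref{heights} and \eqref{positions} for $n\,\Xi_{n,\beta}$ converge to those for $\Sine_\beta$. We mark the quantities attached to $n\,\Xi_{n,\beta}$ with a superscript $n$.

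By Theorem \ref{limit} and Skorokhod's representation theorem, we may assume that $n\,\Xi_{n,\beta}$ converges vaguely to $\Sine_\beta$ almost surely. Almost surely, none of $0,1,t_1,\dots,t_m$ is a point of the limit. It follows that $H^n(t)=H(t)$ at these values of $t$ for all large $n$, and that $X^n_j\to X_j$ for every $j\geq1$.

By Lemma \ref{moments} below, all moments of the $H^n(t_i)$ are bounded uniformly in $n$. As $F$ has polynomial growth, the variables $F(H^n(t_1),\dots,H^n(t_m))$ are uniformly integrable, and their expectations converge.

For the positions, set
\[S^n=\sum_{j=1}^{H^n(1)}G(X^n_j,\dots,X^n_{j+m-1}),\]
and define $S$ in the same way for $\Sine_\beta$. Then $S^n\to S$ almost surely. By \eqref{campbell},
\[\E\,S^n=\frac1{2\pi}\E\,G(Y^n_0,\dots,Y^n_{m-1}),\]
and likewise for $S$. Let $Z^n$ be the $m$-th point of $n\,\Xi_{n,\beta}$ to the right of $1$. There are constants $C$ and $p$, depending only on $G$, such that
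\[|S^n|\leq C\,H^n(1)\,(1+Z^n)^p.\]
Lemma \ref{moments} with $u=-1$ gives
\[\Prob(Z^n>1+s)=\Prob\big(N^n((1,1+s])<m\big)\leq\exp\Big(m-\frac{(1-e^{-1})s}{2\pi}\Big).\]
By the Cauchy--Schwarz inequality, $(S^n)_n$ is bounded in $L^2$, so $\E\,S^n\to\E\,S$. The same argument with $|G|$ in place of $G$ shows that $G(Y_0,\dots,Y_{m-1})$ is integrable under $\Sine_\beta$, which justifies the use of \eqref{campbell} for $S$.
\end{proof}

\begin{lemma}\label{moments}
Let $N$ be the number of points of $n\,\Xi_{n,\beta}$ in an interval of length $s$. For all $n\geq2$, $\beta\geq0$ and $u\in\R$,
\[\E\,e^{uN}\leq\exp\Big(\frac s{2\pi}(e^u-1)\Big).\]
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{difference}
(x_1,x_2)\mapsto\varphi(x_2-x_1)\ \text{ is L-convex for every convex }\varphi:\R\to\R.
\end{equation}
Indeed, the only case to check is, up to symmetry, $x_1\geq y_1$ and $x_2\leq y_2$. Then $y_2-x_1$ and $x_2-y_1$ lie between $x_2-x_1$ and $y_2-y_1$, and the two pairs have the same sum, so the inequality follows from convexity.

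By \eqref{difference} and Theorem \ref{main} (i), which was proved without any growth condition, we may assume that $\beta=0$. Write $s/(2\pi)=n(q+p)$ with $q$ an integer and $p\in[0,1)$. Then $N-nq$ is binomial with parameters $n$ and $p$. Since $u\leq e^u-1$,
\[\E\,e^{uN}=e^{unq}\big(1+p(e^u-1)\big)^n\leq\exp\big(n(q+p)(e^u-1)\big).\qedhere\]
\end{proof}

\section{Proof of the other results}

\begin{proof}[Proof of Proposition \ref{counts}]
\textbf{(i)} The endpoints of $I$ are almost surely not occupied, so we may take $I=(s,t]$. Then $N(I)=H(t)-H(s)$ and $Y_k=Y_k-Y_0$. When $\varphi$ is a maximum of finitely many affine functions, the claim follows from \eqref{difference} and Theorem \ref{main}. A general $\varphi$ is an increasing limit of such functions. Since $N(I)$ and $Y_k$ are integrable, monotone convergence applies. The hole probability corresponds to $\varphi(x)=(1-x)_+$.

\medskip
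\textbf{(ii)} Each of the three quantities has the form $\int fe^{-\beta W}/\int e^{-\beta W}$ with $f$ bounded and independent of $\beta$, because the means of $N(I)$ and $Y_k$ do not depend on $\beta$. As $W$ is bounded below, such a function is real analytic on $(0,\infty)$ and continuous at $0$. It is non-increasing by (i), so it is either strictly decreasing or constant on $[0,\infty)$.

When $\beta\to\infty$, the moduli \eqref{radii} tend to $0$ and $\psi_{n-1}(t)\to nt$ uniformly. By Lemma \ref{functionals}, the three quantities converge to their values for a uniformly rotated regular $n$-gon. We compare these values with those at $\beta=0$. Put $p=|I|/(2\pi)\in(0,1)$.

The hole probabilities are $(1-p)^n$ at $\beta=0$ and $(1-np)_+$ for the polygon, and the first is strictly larger. The variance of $Y_k$ is positive at $\beta=0$ and vanishes for the polygon. Finally, with $a=\lfloor np\rfloor$,
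\[\Var N(I)=\E\big[(N(I)-a)(N(I)-a-1)\big]+(np-a)(a+1-np).\]
The variable inside the expectation is non-negative. It vanishes for the polygon, where $N(I)\in\{a,a+1\}$. Its expectation is positive at $\beta=0$, where $N(I)$ takes at least three values. None of the three functions is therefore constant.

\medskip
\textbf{(iii)} Let $\beta<\beta'$, and let $V$ and $V'$ denote the same statistic, $N(I)$ or $Y_k$, at these two values. By (i) they have the same mean, so
\[\Var V-\Var V'=2\int_0^\infty\big(\E(V-a)_+-\E(V'-a)_+\big)\,da.\]
The variances are finite by the proof of Theorem \ref{main} (ii). The integrand is continuous and non-negative. If the variances were equal, it would vanish identically, and $V$ and $V'$ would have the same law.

For $N(I)$, this contradicts the second assertion of Theorem \ref{tails}. For $Y_k$, we apply \eqref{campbell} to $g(x,y)=\mathbf{1}_{\{x\leq0,\ x+y_k>s\}}$ with $s>0$. The indices $j$ such that $X_j\leq0$ and $X_{j+k}>s$ are those with $H(s)-k<j\leq0$. Hence
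\[\frac1{2\pi}\E(Y_k-s)_+=\E(k-H(s))_+.\]
The right-hand side lies between $\Prob(H(s)\leq k-1)$ and $k\,\Prob(H(s)\leq k-1)$. By the first assertion of Theorem \ref{tails}, its logarithm is equivalent to $-\beta s^2/64$ as $s\to\infty$. Thus the law of $Y_k$ determines $\beta$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
By monotone approximation, we may assume that $\varphi$ is also Lipschitz. Given $t_1,\dots,t_m$, set
\[M(x)=\max_i(x_i-\rho t_i),\qquad\mu(x)=\min_i(x_i-\rho t_i),\qquad F(x)=\varphi(M(x)-\mu(x)).\]
The function $F$ is translation invariant, and
\begin{align*}
M(x\vee y)&=M(x)\vee M(y),&\mu(x\vee y)&\geq\mu(x)\vee\mu(y),\\
M(x\wedge y)&\leq M(x)\wedge M(y),&\mu(x\wedge y)&=\mu(x)\wedge\mu(y).
\end{align*}
Using first that $\varphi$ is non-decreasing and then \eqref{difference}, we get
\begin{align*}
F(x\vee y)+F(x\wedge y)&\leq\varphi\big((M(x)\vee M(y))-(\mu(x)\vee\mu(y))\big)\\
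&\qquad+\varphi\big((M(x)\wedge M(y))-(\mu(x)\wedge\mu(y))\big)\\
&\leq F(x)+F(y).
\end{align*}
So $F$ is L-convex and Theorem \ref{main} applies. Take for the $t_i$ the dyadic subdivisions of $[0,L]$, endpoints included. Since $H$ is right-continuous, $F(H(t_1),\dots,H(t_m))$ increases to $\varphi(D_L)$. The first claim follows by monotone convergence.

For the second claim, let
\[K(x,c)=\sum_{j=0}^{m-1}|x_j-j/\rho-c|^p,\qquad G(x)=\min_{c\in\R}K(x,c).\]
The function $G$ is continuous, translation invariant and of polynomial growth. By \eqref{difference}, $K$ is submodular in $(x,c)$, and partial minimization preserves submodularity \cite{Topkis}. Explicitly, if $c$ and $c'$ are minimizers for $x$ and $y$, then
\[G(x\vee y)+G(x\wedge y)\leq K(x\vee y,c\vee c')+K(x\wedge y,c\wedge c')\leq G(x)+G(y).\]
Thus $G$ is L-convex. Since $\Delta_{m,p}=G(Y_0,\dots,Y_{m-1})$, Theorem \ref{main} gives the claim.
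\end{proof}

\section{Appendix}

The first statement is the matrix model of Killip and Nenciu \cite[Theorem 1.2 and Proposition B.2]{KN}, written in terms of the Pr\"ufer phase as in \cite[Section 2]{KS}. In the notation of the latter paper, $e^{i\psi_k(t)}=B_k(e^{it})$.

\begin{theorem}[Killip--Nenciu]\label{KN}
Let $\beta>0$. Let $\alpha_0,\dots,\alpha_{n-2},\eta$ be independent, with $\eta$ uniform on $[0,2\pi)$ and each $\alpha_k$ rotation invariant with
\[\Prob(|\alpha_k|>r)=(1-r^2)^{\beta(k+1)/2},\qquad0\leq r\leq1.\]
Then the set defined by \eqref{prufer} and \eqref{points} has the law of $\Xi_{n,\beta}$.
\end{theorem}

The convergence in the next statement is proved in \cite{KS}. The limit is identified with the process $\Sine_\beta$ of \cite{VV09} in \cite{Nakano,VV17}.

\begin{theorem}\label{limit}
For $\beta>0$, the process $n\,\Xi_{n,\beta}$ converges in law to $\Sine_\beta$ for the vague topology. The limit is stationary and simple, has intensity $1/(2\pi)$, and is almost surely unbounded in both directions.
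\end{theorem}

The following estimates come from \cite{VV09} and \cite{HV} respectively. They are used only for the strict inequalities in Proposition \ref{counts} (iii).

\begin{theorem}[Valk\'o--Vir\'ag, Holcomb--Valk\'o]\label{tails}
Let $\beta>0$ and let $H$ be the counting function of $\Sine_\beta$.
\begin{enumerate}
\item For a fixed integer $k\geq0$, $\log\Prob(H(s)\leq k)\sim-\beta s^2/64$ as $s\to\infty$.
\item For fixed $s>0$, $\log\Prob(H(s)\geq k)\sim-\frac\beta2k^2\log k$ as $k\to\infty$.
\end{enumerate}
\end{theorem}

\end{document}
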